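# Strict inequalities for the Gaussian free field and random interlacements: $0<h_*<\sqrt{2u_*}<\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h_*$ be the critical level for level-set percolation of the discrete Gaussian free field, and let $u_*$ be the critical intensity for the vacant set of random interlacements. Sznitman's isomorphism theorem, as refined by Lupu, gives $0\le h_*\le\sqrt{2u_*}$. We prove that on every transient graph of bounded degree the first inequality is strict, and that the second is strict whenever $h_*<\infty$. The second statement is new even on $\mathbb Z^d$. We also prove $u_*<\infty$ on every transient quasi-transitive graph, so both models have a non-trivial phase transition on all such graphs. The main tool is a differential form of the isomorphism that records by how much the field overshoots the level.

## 1. Introduction

### Setting

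Let $G$ be an infinite, connected, locally finite simple graph with vertex set $V$ and symmetric weights $c_{xy}>0$ on its edges. Put $\lambda_x=\sum_y c_{xy}$ and $p_{xy}=c_{xy}/\lambda_x$. We assume that the walk $(X_n)$ with transition probabilities $p_{xy}$ is transient. Its law from $x$ is $P_x$, and its Green function is $g(x,y)=\lambda_y^{-1}\sum_nP_x(X_n=y)$.

For finite $S\subset V$, let $\partial S$ be the outer vertex boundary, and put
$$e_S(x)=\lambda_xP_x(X_n\notin S\text{ for all }n\ge1)\,1_S(x),\qquad \operatorname{cap}S=\sum_xe_S(x).$$

The Gaussian free field $\varphi$ is the centered Gaussian field with covariance $g$. The vacant set $\mathcal V^u$ of random interlacements at level $u$ is characterized by $\mathbb P(S\subset\mathcal V^u)=e^{-u\operatorname{cap}S}$. We take $\varphi$ and $\mathcal V^u$ independent, and define
$$h_*=\sup\{h:\mathbb P(\{\varphi\ge h\}\text{ has an infinite cluster})>0\},$$
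$$u_*=\sup\{u\ge0:\mathbb P(\mathcal V^u\text{ has an infinite cluster})>0\}.$$

### Previous results

Let $L_{x,u}$ be the occupation times of the interlacement. Sznitman [15] proved that $(L_{x,u}+\frac12\varphi_x^2)_{x}$ has the same law as $(\frac12(\varphi_x+\sqrt{2u})^2)_x$. He ended by asking about the scope of this identity as a transfer mechanism between the two models.

Lupu [10] refined the identity to a coupling in which $\{\varphi\ge\sqrt{2u}\}\subset\mathcal V^u$. Together with the bound $h_*\ge0$ of Bricmont, Lebowitz and Maes [3] (see [1] for general graphs), this gives
$$0\le h_*\le\sqrt{2u_*}.$$
To my knowledge, the best results beyond these bounds are the following.

* **Is $h_*>0$?** This was proved on $\mathbb Z^d$ for large $d$ by Rodriguez and Sznitman [12], and for all $d\ge3$ by Drewitz, Prévost and Rodriguez [6]. The latter authors [7] extended it to graphs with two-sided polynomial bounds on volume and Green function and a sectional isoperimetric condition. It is also known for classes of trees [17, 1, 5]. On supercritical Bernoulli clusters, Chiarini, Liu and Nitzschner [4] obtain $0\le h_*<\infty$.

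* **Is $h_*<\sqrt{2u_*}$?** Sznitman raised this for $\mathbb Z^d$ in [16] and returned to it in [18]. It has been proved only for classes of trees [17, 1].

* **Is $0<u_*<\infty$?** This is known on $\mathbb Z^d$ [14, 13], on the graphs of [7], on Bernoulli clusters [4], and on classes of trees. Teixeira [19] proved $u_*<\infty$ on nonamenable graphs, and $u_*>0$ on certain products $G\times\mathbb Z$. These results do not cover general transient transitive graphs.

### New results

**Theorem 1.** *On every transient quasi-transitive graph with unit weights, and in particular on $\mathbb Z^d$ for all $d\ge3$,*
$$0<h_*<\sqrt{2u_*}<\infty .$$

This follows from three theorems that require no symmetry. They use two hypotheses:

* **(B)** Every vertex $x$ has degree at most $\Delta$, and $\lambda_x\le\Delta$.
* **(E)** Every edge has weight $c_{xy}\ge1$.

Both hold for unit weights and maximal degree $\Delta$.

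**Theorem 2.** *Assume (B). Put $h_0=2^{-\Delta-2}\Delta^{-1/2}$ and let $0\le h\le h_0$. For finite $A\subset V$, let $K$ be the union of the clusters of $\{\varphi\ge h\}$ that meet $A$, and let $\bar K=A\cup K\cup\partial K$. Then*
$$\mathbb E\Big[\exp\Big(\tfrac12(h_0-h)^2\operatorname{cap}\bar K\Big);\ |K|<\infty\Big]\le1.\tag{1}$$
*Consequently $h_*\ge h_0$ and $u_*\ge h_0^2/2$. Almost surely, both $\{\varphi>0\}$ and $\{\varphi<0\}$ have an infinite cluster.*

For $h<h_0$, inequality (1) also gives an exponential tail for the capacity of finite clusters. It bounds the probability that $A$ is disconnected from infinity by $\exp(-\frac12(h_0-h)^2\operatorname{cap}A)$.

Write $C_o(T)$ for the cluster of $o$ in $T\subset V$, which is empty if $o\notin T$. Write $\preceq$ for stochastic domination with respect to inclusion.

**Theorem 3.** *Assume (B) and (E), and put*
$$U(h)=\frac{h^2}2+\frac1{2\Delta}\log\Big(1+\frac h{3\Delta}\Big).$$
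*For all $o\in V$, $u\ge0$ and $0\le a\le h$,*
$$C_o\big(\{\varphi\ge h\}\cap\mathcal V^u\big)\ \preceq\ C_o\big(\{\varphi\ge a\}\cap\mathcal V^{\,u+U(h)-U(a)}\big).\tag{2}$$
*In particular $C_o(\{\varphi\ge h\})\preceq C_o(\mathcal V^{U(h)})$, and $u_*\ge U(h_*)$. Hence $h_*<\sqrt{2u_*}$ whenever $h_*<\infty$.*

For the last theorem, let $B_r(x)$ be the ball in the graph distance $d$, and put
$$b(r)=\sup_x|B_r(x)|,\qquad\gamma(r)=\sup\{g(x,y):d(x,y)\ge r\}.$$

**Theorem 4.** *Assume (B) and $\gamma(0)<\infty$. Suppose there are numbers $m_k\ge1$ with*
$$\sum_{k\ge0}m_k\,\gamma(2^{k-1})<\infty,\qquad\sum_{k\ge0}\frac{\log b(2^{k+2})}{m_k}<\infty .\tag{3}$$
*Then $u_*<\infty$.*

**Remarks.**

1. Hypothesis (B) cannot simply be dropped. Abächerli and Sznitman [1] give a transient tree of unbounded degree with $h_*=u_*=0$.
2. The logarithm in $U$ has the best possible order. If $C_o(\{\varphi\ge h\})\preceq C_o(\mathcal V^u)$, then $\mathbb P(\varphi_o\ge h)\le e^{-u/g(o,o)}$. Thus $u\le h^2/2+g(o,o)\log h+O(1)$ as $h\to\infty$.
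3. Together with the finiteness results of [4], Theorems 2 and 3 give $0<h_*<\sqrt{2u_*}<\infty$ on the infinite cluster of supercritical bond percolation on $\mathbb Z^d$, $d\ge3$.
4. We prove nothing about percolation at the critical parameters themselves, and no upper bound on $u_*$ in terms of $h_*$.

### Method and credits

Theorem 2 starts from the idea of [3] to average the field over the boundary of a cluster with respect to harmonic measure. We use this in a differential form, as Drewitz, Prévost and Rodriguez [8] do on the cable graph. The new point is that on a discrete graph this average lies a fixed amount below the level. We prove it by a local modification in the spirit of Aizenman and Grimmett [2], made at a vertex sampled from the equilibrium measure.

For Theorem 3 we use the mixed model $\{\varphi\ge h\}\cap\mathcal V^u$, which Sznitman [18] proposed as a route to the strict inequality. The new ingredients are an exact formula for its two partial derivatives (Proposition 6) and an overshoot bound (Lemma 8).

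Theorem 4 compares entropy with capacity, as in Ráth's proof on $\mathbb Z^d$ [11]. A greedy Frostman-type selection replaces the tree embeddings and makes the argument work for arbitrary growth.

## 2. Preliminaries

We use the following standard facts. Throughout, $S,S',\Lambda$ are finite subsets of $V$, and $H_S=\inf\{n\ge0:X_n\in S\}$.

**(P1) Potential theory.** We have $\sum_yg(x,y)e_S(y)=1$ for $x\in S$. Capacity is increasing, and
$$\operatorname{cap}S\ge\Big(\sum_{x,y}\mu(x)g(x,y)\mu(y)\Big)^{-1}$$
for every probability measure $\mu$ on $S$. For $S\subset S'$, the sweeping identity holds:
$$e_S(v)=\sum_xe_{S'}(x)\,P_x(H_S<\infty,\ X_{H_S}=v).$$

**(P2) Markov property.** Given $\varphi|_S$, the field $(\varphi_y)_{y\notin S}$ is Gaussian with mean $E_y[\varphi_{X_{H_S}};H_S<\infty]$. Its covariance is $g^S\ge0$, the Green function of the walk killed on entering $S$. Given $(\varphi_w)_{w\ne y}$, the variable $\varphi_y$ is Gaussian with mean $\sum_wp_{yw}\varphi_w$ and variance $1/\lambda_y$.

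**(P3) Shifts.** For bounded measurable $J:\mathbb R^S\to\mathbb R$,
$$\frac d{dh}\,\mathbb E\,J(\varphi|_S-h)=-\mathbb E\Big[J(\varphi|_S-h)\sum_xe_S(x)\varphi_x\Big].$$
To see this, differentiate the Gaussian density and use $(g|_{S\times S})^{-1}\mathbf 1=e_S$.

**(P4) Positive association.** Condition $\varphi|_\Lambda$ to lie in a product of nondegenerate intervals. Then increasing square-integrable functions of $\varphi|_\Lambda$ are nonnegatively correlated. Indeed, (P2) shows that the inverse covariance matrix has nonpositive off-diagonal entries. The conditioned density therefore satisfies the FKG lattice condition, which implies association [9].

**(P5) Interlacements** [14, 19]. In law, $\mathcal V^u\cap\Lambda$ is obtained by removing from $\Lambda$ the ranges of a Poisson$(u\operatorname{cap}\Lambda)$ number of independent walks, each started from $e_\Lambda/\operatorname{cap}\Lambda$.

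**(P6) Truncated Gaussians.** Let $Z$ be an $N(\mu,1/\lambda)$ variable conditioned to be positive, and write $\mu_\pm=\max(\pm\mu,0)$. Then
$$\frac1{2(\sqrt\lambda+\lambda\mu_-)}\le\mathbb EZ\le\mu_++\lambda^{-1/2}.$$
Indeed, the hazard rate $r$ of a standard Gaussian satisfies $r(t)\le1+t_+$. The upper bound follows from $\mathbb EZ=\mu+\lambda^{-1/2}r(-\mu\sqrt\lambda)$. The density of $Z$ is at most $\sqrt\lambda\,r(\mu_-\sqrt\lambda)\le\sqrt\lambda+\lambda\mu_-$. The lower bound follows because a positive variable with density at most $\rho$ has mean at least $1/(2\rho)$.

At level $h$, we call a vertex $x$ *open* if $\varphi_x\ge h$, and *closed* otherwise.

## 3. Percolation at a positive level

Assume (B) and fix a finite set $A$. For finite $B$ put $\bar B=A\cup B\cup\partial B$. Write $K_h$ for the set $K$ of Theorem 2.

The possible finite values of $K_h$ are the sets $B$ all of whose components meet $A$, including $B=\emptyset$. For such $B$,
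$$\{K_h=B\}=\{\varphi\ge h\text{ on }B,\ \varphi<h\text{ on }\bar B\setminus B\}.$$
All neighbours of $B$ lie in $\bar B$, so $e_{\bar B}$ is carried by $\bar B\setminus B$. Hence, when $K_h$ is finite,
$$D_h:=\sum_ve_{\bar K_h}(v)\,(h-\varphi_v)\ge0 .$$
By (P3),
$$\frac d{dh}\mathbb P(K_h=B)=\mathbb E\big[D_h-h\operatorname{cap}\bar B;\ K_h=B\big].\tag{4}$$

The next lemma says that $D_h$ is on average a fixed fraction of the capacity. Expressions containing a factor $W(K)$ are understood to vanish when $K$ is infinite.

**Lemma 5.** *Let $W$ be a nonnegative function on finite sets. Suppose that $W(B)\operatorname{cap}\bar B$ is bounded, and that $W(B)\le\frac54W(B\cup\{v\})$ for all $B$ and $v$. Then for every $h\ge0$,*
$$\mathbb E[W(K_h)D_h]\ge h_0\,\mathbb E[W(K_h)\operatorname{cap}\bar K_h].$$

*Proof.* Write $K=K_h$, $\varepsilon=2h_0$ and $I=[h-\varepsilon,h)$. We show that, on average, vertices with $\varphi_v\in I$ carry at most half of the equilibrium measure.

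For $v\in V$, let $K^v$ be the union of the clusters of $\{\varphi\ge h\}\setminus\{v\}$ that meet $A$. Put
$$Y_v=W(K^v)\,e_{\overline{K^v}}(v)\,1\{\text{every open neighbour of }v\text{ lies in }K^v\}.$$
This is a function of $(\varphi_w)_{w\ne v}$. If $v$ is closed, then $K^v=K$.

*Step 1: closing the unexplored neighbours.* Fix a finite $B$ and $v\in\bar B\setminus B$. Condition on $\varphi|_{\bar B}$, on the event $\{K=B\}$.

A walk started outside $\bar B$ can enter $\bar B$ only at a closed vertex. Since $h\ge0$, (P2) shows that the conditional mean is at most $h$ outside $\bar B$. The conditional covariances are nonnegative. By Slepian's inequality, the at most $\Delta$ neighbours of $v$ outside $\bar B$ are therefore all closed with conditional probability at least $2^{-\Delta}$.

Every open vertex of $\bar B$ lies in $B$. Summing over $B$ gives
$$\mathbb E[W(K)e_{\bar K}(v);\ \varphi_v\in I]\le2^\Delta\,\mathbb E[Y_v;\ \varphi_v\in I].\tag{5}$$

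*Step 2: resampling $\varphi_v$.* Given the other coordinates, $\varphi_v$ has density at most $\sqrt{\Delta/(2\pi)}$. Thus
$$\mathbb E[Y_v;\ \varphi_v\in I]\le\varepsilon\sqrt{\Delta/(2\pi)}\;\mathbb E\,Y_v.\tag{6}$$

*Step 3: summing over $v$.* We claim that in every configuration,
$$\sum_vY_v\le\tfrac94\,W(K)\operatorname{cap}\bar K.\tag{7}$$
For closed $v$ we have $Y_v\le W(K)e_{\bar K}(v)$. So closed vertices contribute at most $W(K)\operatorname{cap}\bar K$.

Now let $v$ be open with $Y_v>0$. Then $K^v$ is finite and $v\in\overline{K^v}$, so $v$ lies in $A$ or is adjacent to $K^v$. All its open neighbours lie in $K^v$. Therefore $K=K^v\cup\{v\}$, and $W(K^v)\le\frac54W(K)$.

Apply the sweeping identity to $\overline{K^v}\subset\bar K$. A starting point $x\in\overline{K^v}$ can contribute only if $x=v$, and $e_{\bar K}(v)=0$ because $v\in K$. Hence
$$e_{\overline{K^v}}(v)\le\sum_{x\in\bar K\setminus\overline{K^v}}e_{\bar K}(x).$$
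Each $x\in\bar K\setminus\overline{K^v}$ has $v$ as its only neighbour in $K$. These sets are therefore disjoint for different $v$. So open vertices contribute at most $\frac54W(K)\operatorname{cap}\bar K$, which proves (7).

*Conclusion.* We have $\frac94<\sqrt{2\pi}$ and $2^\Delta\sqrt\Delta\,\varepsilon=\frac12$. So (5)–(7) give
$$\mathbb E\Big[W(K)\sum_ve_{\bar K}(v)1\{\varphi_v\in I\}\Big]\le\tfrac12\,\mathbb E[W(K)\operatorname{cap}\bar K].$$
Every other vertex charged by $e_{\bar K}$ has $h-\varphi_v>\varepsilon$. Thus $\mathbb E[W(K)D_h]\ge\frac\varepsilon2\mathbb E[W(K)\operatorname{cap}\bar K]$. ∎

**Proof of Theorem 2.** Fix $q\in[\frac45,1)$ and $N>0$. For $t\in[0,h_0]$, put
$$W_t(B)=q^{|B|}\exp\Big(\tfrac12(h_0-t)^2\min(\operatorname{cap}\bar B,N)\Big).$$
The quantity $\operatorname{cap}\bar B$ is increasing in $B$ and is at most $\Delta(|A|+(\Delta+1)|B|)$. So $W_t$ satisfies the hypotheses of Lemma 5, and $W_t(B)\operatorname{cap}\bar B$ is bounded uniformly in $t$ and $B$.

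Since $\partial_tW_t(B)\ge-(h_0-t)W_t(B)\operatorname{cap}\bar B$, formula (4) gives
$$\frac d{dt}\big(W_t(B)\,\mathbb P(K_t=B)\big)\ge W_t(B)\,\mathbb E\big[D_t-h_0\operatorname{cap}\bar B;\ K_t=B\big].$$
Integrate over $t\in[h,h_0]$ and sum over $B$. Tonelli's theorem applies separately to the two terms on the right, and the subtracted term is finite. By Lemma 5 the result is nonnegative. Therefore
$$\mathbb E\,W_h(K_h)\le\mathbb E\,W_{h_0}(K_{h_0})\le1.$$
Letting $q\uparrow1$ and $N\uparrow\infty$ proves (1).

For $0\le h<h_0$ and every finite $A$, it follows that
$$\mathbb P(\{\varphi\ge h\}\text{ has no infinite cluster})\le\exp\big(-\tfrac12(h_0-h)^2\operatorname{cap}A\big).$$

Capacities of finite sets are unbounded. Indeed, let $\mu$ be the exit distribution from a finite set $\Lambda\ni o$ for the walk started at $o$. Then
$$\sum_{x,y}\mu(x)g(x,y)\mu(y)=\sum_y\mu(y)g(y,o).$$
The right side is $\lambda_o^{-1}$ times the expected number of visits to $o$ after the first exit from $\Lambda$. It tends to $0$ as $\Lambda\uparrow V$, so $\operatorname{cap}\partial\Lambda\to\infty$ by (P1).

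Thus $\{\varphi\ge h\}$ almost surely has an infinite cluster for each $h<h_0$. The statement about the two signs follows by symmetry. The bound $u_*\ge h_0^2/2$ follows from the Lupu–Sznitman domination, which we rederive on every transient graph as (10) below. ∎

## 4. A strict transfer from the free field to interlacements

### 4.1 A differential form of the isomorphism

This subsection needs neither (B) nor (E). Fix a finite set $\Lambda$ and a real function $F$ on the subsets of $\Lambda$. Put
$$O_h=\{x\in\Lambda:\varphi_x\ge h\},\qquad\Phi(h,u)=\mathbb E\,F(O_h\cap\mathcal V^u).$$
The function $\Phi$ is a finite sum of products of a smooth function of $h$ and a smooth function of $u\ge0$.

Let $X$ be a walk independent of $\varphi$ and $\mathcal V^u$, and write $\mathbf E=\sum_xe_\Lambda(x)\,\mathbb E\otimes E_x$. Delete the vertices visited by $X$ one at a time, and put
$$F_n=F\big((O_h\cap\mathcal V^u)\setminus\{X_0,\dots,X_{n-1}\}\big),\qquad n\ge0 .$$

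**Proposition 6.** *For all $h\in\mathbb R$ and $u\ge0$,*
$$-\partial_u\Phi=\sum_{n\ge0}\mathbf E\,[F_n-F_{n+1}],\tag{8}$$
$$-\partial_h\Phi=\sum_{n\ge0}\mathbf E\,[\varphi_{X_n}(F_n-F_{n+1})].\tag{9}$$

*Proof.* The difference $F_n-F_{n+1}$ vanishes unless $X$ visits a vertex of $\Lambda$ for the first time at step $n$. So both series converge absolutely.

By (P5), the derivative in $u$ is $\operatorname{cap}\Lambda$ times the mean change in $F$ caused by one additional walk. This is (8), after telescoping.

For (9), (P3) gives $-\partial_h\Phi=\mathbf E[\varphi_{X_0}F_0]$. Given $\mathcal V^u$ and $X_0,\dots,X_n$, the variable $F_{n+1}$ does not depend on the coordinate $\varphi_{X_n}$, because $X_n$ has been deleted. By (P2), and then the Markov property of the walk,
$$\mathbf E[\varphi_{X_n}F_{n+1}]=\mathbf E\Big[\sum_wp_{X_nw}\,\varphi_w\,F_{n+1}\Big]=\mathbf E[\varphi_{X_{n+1}}F_{n+1}].$$
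Consequently, for every $N$,
$$\mathbf E[\varphi_{X_0}F_0]=\sum_{n<N}\mathbf E[\varphi_{X_n}(F_n-F_{n+1})]+\mathbf E[\varphi_{X_N}F_N].$$

The variable $F_N$ depends on the field only through $\varphi|_\Lambda$. Conditioning on $\varphi|_\Lambda$ and using (P2),
$$\big|\mathbf E[\varphi_{X_N}F_N]\big|\le\|F\|_\infty\;\mathbb E\Big[\max_\Lambda|\varphi|\Big]\;\sum_xe_\Lambda(x)P_x(X_n\in\Lambda\text{ for some }n\ge N).$$
This tends to $0$ by transience. ∎

Suppose $F$ is increasing. Then $F_n-F_{n+1}\ge0$, and $\varphi_{X_n}\ge h$ whenever this difference is nonzero. So $-\partial_h\Phi\ge h\,(-\partial_u\Phi)$.

For $h\geq0$, it follows that $t\mapsto\Phi(t,(h^2-t^2)/2)$ is nonincreasing on $[0,h]$. Hence $\Phi(h,0)\le\Phi(0,h^2/2)$. Since $\Lambda$ and $F$ are arbitrary, we recover the known domination
$$\{\varphi\ge h\}\preceq\mathcal V^{h^2/2}.\tag{10}$$

This argument discards the overshoot $\varphi_{X_n}-h$. We now bound the overshoot from below when $F$ is a function of one cluster.

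### 4.2 The overshoot

Assume (B) and (E). For $h\ge0$, put
$$\kappa(h)=\frac1{2\Delta(h+3\Delta)},\qquad\text{so that}\qquad U'(h)=h+\kappa(h).$$

Conditioning many vertices to be closed can push the field far down, and this makes overshoots small. The next lemma shows that this does not happen if each of those vertices has an open neighbour.

**Lemma 7.** *Let $h\ge0$. Let $S^+,S^-$ be disjoint finite sets such that every vertex of $S^-$ has a neighbour in $S^+$. Let*
$$R=\{\varphi\ge h\text{ on }S^+,\ \varphi<h\text{ on }S^-\}.$$
*Then $\mathbb E[\varphi_z\mid R]\ge h+\kappa(h)$ for every $z\in S^+$.*

*Proof.* Put $S=S^+\cup S^-$, and define
$$m(y)=\mathbb E[(h-\varphi_y)_+\mid R],\qquad M=\max\big(\{h\}\cup\{m(y):y\in S^-\}\big)<\infty .$$
Note that $m=0$ on $S^+$.

We first show that
$$m(y)\le M+1\qquad\text{for all }y\in S\cup\partial S.\tag{11}$$
This is clear for $y\in S$. For $y\in\partial S$, (P2) gives
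$$h-\varphi_y=h\,P_y(H_S=\infty)+\sum_{w\in S}P_y(H_S<\infty,X_{H_S}=w)(h-\varphi_w)+\zeta,$$
where $\zeta$ is a centered Gaussian of variance $g^S(y,y)$, independent of $\varphi|_S$. By (E), the walk steps from $y$ into $S$ with probability at least $1/\lambda_y$, so $g^S(y,y)\le1$. Taking positive parts and expectations given $R$ proves (11).

Next put $\mu_y=\sum_wp_{yw}(h-\varphi_w)$, and let $y\in S^-$. Given $R$ and all other coordinates, $h-\varphi_y$ is $N(\mu_y,1/\lambda_y)$ conditioned to be positive. Since $\lambda_y\ge1$, (P6) gives
$$m(y)\le\sum_wp_{yw}m(w)+1.$$
Some neighbour $w$ of $y$ lies in $S^+$, and for it $m(w)=0$ and $p_{yw}\ge1/\Delta$. By (11),
$$m(y)\le(1-1/\Delta)(M+1)+1 .$$
If $M>h$, choose $y\in S^-$ with $m(y)=M$. The last inequality then gives $M+1\le2\Delta$. So in all cases $M+1\le h+2\Delta$.

Finally, let $z\in S^+$. Given $R$ and all other coordinates, $\varphi_z-h$ is $N(-\mu_z,1/\lambda_z)$ conditioned to be positive. By (P6), its mean is at least $1/\big(2\Delta(1+(\mu_z)_+)\big)$. By (11), $\mathbb E[(\mu_z)_+\mid R]\le h+2\Delta$. Jensen's inequality gives
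$$\mathbb E[\varphi_z-h\mid R]\ge\frac1{2\Delta(1+h+2\Delta)}\ge\kappa(h).\qquad∎$$

**Lemma 8.** *Let $o\in\Lambda$, and let $F(\cdot)=f(C_o(\cdot))$ with $f$ increasing. For deterministic $T\subset\Lambda$ and $z\in V$, put*
$$\nabla=F(O_h\cap T)-F\big((O_h\cap T)\setminus\{z\}\big)\ge0.$$
*Then $\mathbb E[\varphi_z\nabla]\ge U'(h)\,\mathbb E[\nabla]$ for every $h\ge0$.*

*Proof.* We may assume $o,z\in T$, since otherwise $\nabla=0$. We cover $\{\nabla\ne0\}$ by disjoint events of the form considered in Lemma 7.

If $z=o$, use the single event $R=\{\varphi_o\ge h\}$, and put $B=\emptyset$.

If $z\ne o$, then $\nabla\ne0$ requires that $z$ be open and adjacent to $C_o((O_h\cap T)\setminus\{z\})$. Let $B\subset T\setminus\{z\}$ be a connected set with $o\in B$ and $z\in\partial B$. The event that this cluster equals $B$ and $z$ is open is exactly the event $R$ with
$$S^+=B\cup\{z\},\qquad S^-=(\partial B\cap T)\setminus\{z\}.$$
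Every vertex of $S^-$ has a neighbour in $S^+$. These events are disjoint as $B$ varies.

In both cases, on $R$ we have $\nabla=F(O_h\cap T)-f(B)$. The right side is an increasing function of $\varphi|_\Lambda$. By (P4) and Lemma 7,
$$\mathbb E[\varphi_z\nabla\mid R]\ge\mathbb E[\varphi_z\mid R]\;\mathbb E[\nabla\mid R]\ge(h+\kappa(h))\,\mathbb E[\nabla\mid R].$$
Multiply by $\mathbb P(R)$ and sum over the events $R$. ∎

### 4.3 Proof of Theorem 3

Take $F$ as in Lemma 8. In the $n$th term of (9), condition on $\mathcal V^u$ and on the walk. Apply Lemma 8 with
$$T=(\Lambda\cap\mathcal V^u)\setminus\{X_0,\dots,X_{n-1}\},\qquad z=X_n.$$
Summing over $n$ and comparing with (8), we obtain
$$-\partial_h\Phi(h,u)\ge U'(h)\,\big(-\partial_u\Phi(h,u)\big)\qquad\text{for all }h,u\ge0.$$
So $t\mapsto\Phi(t,u+U(h)-U(t))$ is nonincreasing on $[a,h]$, and
$$\Phi(h,u)\le\Phi(a,u+U(h)-U(a)).$$

Now let $f$ be an increasing function on subsets of $V$ that depends on finitely many vertices. As $\Lambda\uparrow V$, the cluster of $o$ inside $\Lambda$ increases to the full cluster. So the last inequality passes to the limit. Such functions determine stochastic domination, and (2) follows.

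Taking $u=a=0$ gives $C_o(\{\varphi\ge h\})\preceq C_o(\mathcal V^{U(h)})$. If $0\le h<h_*$, then for some $o$ the first cluster is infinite with positive probability, so $u_*\ge U(h)$.

By Theorem 2, $h_*>0$. Letting $h\uparrow h_*$ gives $u_*\ge U(h_*)$, where $U(\infty)=\infty$. If $h_*<\infty$, then $U(h_*)>h_*^2/2$. ∎

## 5. Finiteness of the critical parameters

**Proof of Theorem 4.** Fix $o\in V$ and $n\ge1$. We show that every infinite self-avoiding path from $o$ contains a set of capacity at least $n/L'$, belonging to a fixed family of at most $e^{Ln}$ sets. The constants $L$ and $L'$ will not depend on $o$ or $n$.

*Selection.* Given such a path $\pi$, start with $S=\emptyset$ and current vertex $x=o$. Repeat the following step.

* If $|S\cap B_{2^k}(x)|<m_k$ for all $k\ge0$, add $x$ to $S$ and move to the next vertex of $\pi$. Call this an *addition*.
* Otherwise take the least $k$ with $|S\cap B_{2^k}(x)|\ge m_k$. Move to the vertex that follows the last visit of $\pi$ to $B_{2^{k+1}}(x)$. Call this a *$k$-jump*.

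Stop after the $n$th addition.

The current vertex moves strictly forward along $\pi$. After a $k$-jump from $x$, it stays at distance more than $2^{k+1}$ from $x$. So the balls $B_{2^k}(x)$ around the starting points of different $k$-jumps are disjoint. Each contains at least $m_k$ points of $S$. Hence there are at most $n/m_k$ jumps of type $k$. By (3), $\sum_k1/m_k<\infty$, so the procedure stops, with $|S|=n$.

*Capacity.* When $x$ is added, fewer than $m_k$ earlier points $y\in S$ satisfy $2^{k-1}<d(x,y)\le2^k$. Therefore
$$\sum_{x,y\in S}g(x,y)\le nL',\qquad L':=\gamma(0)+2\sum_{k\ge0}m_k\gamma(2^{k-1})<\infty.$$
Applying (P1) to the uniform measure on $S$ gives $\operatorname{cap}S\ge n/L'$.

*Counting.* The set $S$ is determined by the *record* of the procedure, meaning the list of the types and destinations of its steps.

A $k$-jump from $x$ lands in $B_{2^{k+2}}(x)$. Give each addition the weight $1/(2\Delta)$, and each $k$-jump the weight $2^{-k-2}/b(2^{k+2})$. The possible steps from any vertex then have total weight at most $1$. Give a record the product of the weights of its steps. Since every record ends at its $n$th addition, no record is a proper prefix of another. So the weights of all records sum to at most $1$.

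Using $b(r)\ge r$ and the bound on the number of $k$-jumps, every record has weight at least $e^{-Ln}$, where
$$L:=\log(2\Delta)+2\sum_{k\ge0}\frac{\log b(2^{k+2})}{m_k}<\infty.$$
There are therefore at most $e^{Ln}$ possible sets $S$.

*Conclusion.* If $C_o(\mathcal V^u)$ is infinite, then one of these sets is vacant. So
$$\mathbb P(|C_o(\mathcal V^u)|=\infty)\le e^{Ln-un/L'}.$$
For $u>LL'$ this tends to $0$ as $n\to\infty$. As $o$ is arbitrary, $u_*\le LL'$. ∎

**Proof of Theorem 1.** A quasi-transitive graph with unit weights satisfies (B) and (E). We use two classical facts about transient quasi-transitive graphs. They come from work of Gromov, Trofimov, Bass, Guivarc'h and Varopoulos; see [20, Sections 5 and 14].

* Either $|B_r(x)|\asymp r^s$ for some integer $s\ge3$, or for every $s$ there is $c_s>0$ with $|B_r(x)|\ge c_sr^s$ for all $r$.
* If $|B_r(x)|\ge cr^s$ for all $r$, then $\sup_{x,y}P_x(X_n=y)\le Cn^{-s/2}$ for all $n\ge1$.

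Since $g(x,y)\le\sum_{n\ge d(x,y)}P_x(X_n=y)$, the second fact gives $\gamma(r)\le C(1+r)^{1-s/2}$ for any such $s>2$.

In the case of polynomial growth, $\gamma(2^{k-1})\le C2^{-k/2}$ and $\log b(2^{k+2})\le C(k+1)$. So (3) holds with $m_k=(k+1)^3$.

In the other case, take $s=8$. Then $\gamma(2^{k-1})\le C8^{-k}$, and bounded degree gives $\log b(2^{k+2})\le C2^k$. So (3) holds with $m_k=4^k$.

Thus $u_*<\infty$ by Theorem 4, and $h_*>0$ by Theorem 2. By Theorem 3, $U(h_*)\le u_*<\infty$. Hence $h_*$ is finite and $h_*<\sqrt{2u_*}$. ∎
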